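# A non-rational homology projective plane with simply connected smooth locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár conjectured that a rational homology projective plane with quotient singularities and simply connected smooth locus is rational. We give a counterexample. It has two singular points, of types $\frac13(1,1)$ and $E_8$, and its minimal resolution is a Dolgachev surface.

## 1. Introduction

A *$\mathbb Q$-homology plane* will mean a normal complex projective surface $S$ with quotient singularities and the Betti numbers of $\mathbb P^2$. Write $S^0$ for its smooth locus.

**Conjecture** (Kollár [Ko1], [Ko2, Conjecture 29]). If $\pi_1(S^0)=1$, then $S$ is rational.

The best previous results that I know all support the conjecture.

* Keum [Ke] proved it, assuming only $H_1(S^0,\mathbb Z)=0$, when the minimal resolution has at most three exceptional curves over each singular point.
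* Hwang and Keum [HK] proved it when $S$ has four or more singular points. Jo, Park and Park [JPP] recently showed that this case never occurs, which settles Kollár's companion conjecture, the algebraic Montgomery–Yang problem.

Non-rational $\mathbb Q$-homology planes exist, for example the surfaces of Ishida and Keum described in [Ke, §4]. I know of no earlier one with $H_1(S^0,\mathbb Z)=0$.

**Theorem A.** There is a $\mathbb Q$-homology plane $S$ with $\pi_1(S^0)=1$ whose minimal resolution has Kodaira dimension $1$. Its singularities are one point $\frac13(1,1)$ and one point $E_8$. The divisor $K_S$ is ample and $K_S^2=1/3$. In particular, Kollár's conjecture is false.

Our proof of simple connectivity resembles an argument of J. A. Chen and M. Chen [CC]. They compute plurigenera from a basket of singularities by Riemann–Roch. They then exclude baskets using geometric inequalities, among them the inequality $P_{m+n}\ge P_m+P_n-1$ that comes from multiplying sections. We work on the universal cover of $S^0$, which has only three possible baskets. The cover might be infinite, so we need a new multiplicative inequality for $L^2$ sections. Below, $h_{(2)}$ denotes the von Neumann dimension of the space of $L^2$ holomorphic sections.

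**Theorem B.** Let an infinite discrete group $\Gamma$ act faithfully, properly and cocompactly by holomorphic isometries on a connected Kähler surface $X$. Let $L$ be an equivariant hermitian holomorphic line bundle. If $X$ contains only countably many irreducible compact curves, then
$$h_{(2)}(L^{\otimes2})\ge 4\,h_{(2)}(L).$$

The construction of $S$ uses other ideas. We combine a binary quartic and a ternary cubic into a genus one curve of degree six, as in Fisher's 6-descent [Fi]. The existence of a $(-3)$-curve then becomes a rank condition, which we solve modulo $7$ and lift by Hensel's lemma. The use of $L^2$ sections on covers follows Atiyah [At] and Kollár [Ko3]. The treatment of finite covers follows work of Reid and of Mendes Lopes–Pardini (see [MP]).

## 2. A family of Dolgachev surfaces

### 2.1. Normal forms

Let $GL_2$ act on binary quartics by $\Phi\mapsto(\det g)^{-2}\Phi\circ g$. Let $GL_3$ act on ternary cubics by $\Phi\mapsto(\det g)^{-1}\Phi\circ g$. Normalize the classical invariants $a(\Phi),b(\Phi)$ to take the values $a,b$ on
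$$z_1(x_1^3+ax_1z_1^2+bz_1^3),\qquad x_2^3+ax_2z_2^2+bz_2^3+3y'^2z_2. \tag{1}$$
Put $y_2=\sqrt{-3}\,y'$, so that the cubic is the curve $E:y^2=x^3+ax+b$. For a form $c$ of the same degree as $\Phi$, and a variable $\lambda$, put
$$\Psi(c)=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\big(a(\Phi+\epsilon c)\,\lambda+b(\Phi+\epsilon c)\big).$$

**Lemma 1.** Let $\Phi$ be a holomorphic family of quartics with a simple root, or of integral cubics.

1. Locally on the base, a change of frame puts $\Phi$ in the form (1).
2. Let $\Sigma$ be the scheme $3\lambda^2+a=2a\lambda+3b=0$ over the base. On $\Sigma$, $\Psi(c)$ is the value of $c$ at $(\lambda:1)$, respectively at $(\lambda:0:1)$. In particular, this map from $\Sigma$ to the projective bundle does not depend on the frame.

*Proof.* At a form (1), the space of all forms is spanned by $\mathfrak{sl}\cdot\Phi$ and the two monomials multiplying $a$ and $b$. So the orbit map from $PGL\times\mathbb A^2$ is étale. Its image consists of the stated forms, which gives (1). Part (2) is clear for the two monomials. On $\mathfrak{sl}\cdot\Phi$ both sides vanish, because $a,b$ are invariants and the partial derivatives of $\Phi$ vanish on $\Sigma$. ∎

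### 2.2. A quartic and a cubic with the same invariants

Fix $k,p\in\mathbb C$. Let $t$ be the coordinate on $\mathbb P^1$, and put $s=1/t$. Define $a,b,r,\delta$ and $\tau=t+\delta$ by
$$a=-\tfrac3{16}(1+24k)=-\tfrac13(p^2+12r),$$
$$b=t-\tfrac1{32}+\tfrac{15}8k+\tfrac94k^2=\tau-\tfrac83pr+\tfrac2{27}p^3 .$$
Put $\Delta(t)=4a^3+27b^2$. Call $(k,p)$ *admissible* if $a\,\delta\,\Delta(0)\,\Delta(-\delta)\ne0$, and assume this from now on.

Let $\mathcal B$ be the orbifold $\mathbb P^1$ with charts $u^2=\tau$ at $t=-\delta$ and $v^3=t$ at $t=0$. The sheaves $\mathcal O(d)$ are pulled back from $\mathbb P^1$. Define orbifold bundles $\mathcal V_2,\mathcal V_3$ of linear forms by the following frames.

| | ordinary finite points | its orbifold chart | at $\infty$ |
|---|---|---|---|
| $\mathcal V_2$ | $A,\ B$ | $\xi=A/u,\ B$ | $e=A+rB,\ sB$ |
| $\mathcal V_3$ | $U,\ V,\ Z$ | $X=U/v,\ Y=vV,\ Z$ | $L,\ sV,\ s^2Z$ |

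Here $L_0=U+kZ+kV$ and $L=L_0-\frac13k^3sZ$. Consider
$$F=A^4/\tau+pA^2B^2+\tau(A+rB)B^3,$$
$$G=sU^3+tV^3-3UVZ+3UZ^2+3kZ^3 .$$
In the orbifold frames these become
$$\xi^4+p\xi^2B^2+u\xi B^3+rB^4,\qquad X^3+Y^3-3XYZ+3vXZ^2+3kZ^3 .$$

Both forms have invariants $(a,b)$. For the quartic this is the usual formula, with $a=-I/3$ and $b=-J/27$. For the cubic, torus weights show that $v$ enters only $b$, through a constant multiple of $v^3$. The constant is $1$, as $X^3+Y^3+3vXZ^2$ shows. At $v=0$ we have the usual formulas for the Hesse pencil.

In the frames at infinity, $s^4F$ and $s^4G$ are regular and have invariants $(s^4a,s^6b)$. Write $\rho=sB$, $m=sV$, $n=s^2Z$. Their values at $s=0$ are
$$\rho^3(e+pr^2\rho),\qquad m^3+3Ln^2+3km^2n-4k^3mn^2+k^5n^3 .$$
The first has a simple root and the second is integral. The two finite zeros of $\Delta$ are simple, so the forms there are nodal. Thus Lemma 1 applies on every chart of $\mathcal B$.

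The local schemes $\Sigma$ glue, with local coordinate $s^2\lambda$ at infinity. The result has length $12$. It consists of two reduced points over the zeros of $\Delta$ and a scheme of length $10$ over $\infty$. Let $\mathcal L_2,\mathcal L_3$ be the pull-backs to $\Sigma$ of the hyperplane bundles. There is an exact sequence
$$0\to\mathcal N\to\mathcal V_2\otimes\mathcal V_3\to\mathcal L_2\otimes\mathcal L_3\to0 .$$
The push-forwards of $\mathcal V_2,\mathcal V_3$ to $\mathbb P^1$ have degrees $-1$ and $-4$. Their orbifold points are distinct, so the push-forward of the tensor product has degree $-11$. Hence
$$\chi(\mathcal N(3))=13-12=1. \tag{2}$$

### 2.3. The surface

**Proposition 2.** Suppose that
$$\mathrm{ev}:H^0(\mathcal V_2\otimes\mathcal V_3(3))\to H^0(\Sigma,\mathcal L_2\otimes\mathcal L_3(3))$$
is not surjective. Then there is a minimal projective elliptic surface $Y\to\mathbb P^1$ with the following properties.

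* Its special fibres have types ${}_2I_0,\ {}_3I_0,\ I_1,\ I_1,\ II^*$.
* Its general fibre is $y^2=x^3+ax+b(t)$.
* It contains a smooth rational curve $C$ with $C^2=-3$, disjoint from the $E_8$ configuration in the $II^*$ fibre.

*Proof.* Work locally in normal frames (1), with $z_1=z_2=1$. For $Q=(x,y)\in E$, the curve
$$\{(x(P-Q),P):P\in E\}\subset\mathbb P^1\times E$$
satisfies a unique bilinear equation. By the addition formula it is
$$\begin{aligned}\beta_Q={}&x^3(x_1-x_2)-2xy\,y_2-x^2(3x_1x_2+a)+2y\,x_1y_2\\&-x(ax_1+3ax_2+6b)-(ax_1x_2+2bx_1+4bx_2-a^2).\end{aligned}$$
The sheaf $\mathcal N$ has basis
$$x_1-x_2,\quad y_2,\quad x_1y_2,\quad 3x_1x_2+a,\quad 2ax_1+3b,\quad 9bx_1-2a^2 .$$
So the coefficients of $x^3,xy,x^2,y,x,1$ in $\beta_Q$ also form a basis of $\mathcal N$. Therefore $Q\mapsto[\beta_Q]$ embeds the whole Weierstrass family, by $|6O|$, in the bundle of lines of $\mathcal N$.

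On a smooth fibre, a change of normal frame preserves the invariant differential up to sign. It is therefore induced by an automorphism $P\mapsto\pm P+T$, and it permutes the curves above. So the local images glue to a family $\varpi:Y_0\to\mathcal B$ with
$$\varpi_*\mathcal O_{Y_0}(1)=\mathcal N^\vee,\qquad R^1\varpi_*\mathcal O_{Y_0}(1)=0.$$

The fibres at the two orbifold points are smooth. At $v=0$, the group $\mu_3$ acts trivially on $\mathcal V_2$ and without fixed points on the Hesse cubic. At $u=0$, the group $\mu_2$ acts trivially on $\mathcal V_3$ and permutes the four roots of the quartic freely. In both cases the group acts on the fibre of $Y_0$ by nontrivial translations. Hence $Y_0$ is an ordinary compact surface, with fibres of multiplicities $3$ and $2$. Its only singularity is the $E_8$ point of $y^2=x^3+s^4ax+s^6b$.

Let $Y$ be the minimal resolution of $Y_0$, and let $\mathfrak f$ be the class of a fibre. Then $e(Y)=12$ and $\chi(\mathcal O_Y)=1$. The canonical bundle formula gives $K_Y\equiv\mathfrak f/6$.

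Let $\mathcal M$ be the pull-back to $Y$ of $\mathcal O_{Y_0}(1)\otimes\varpi^*K_{\mathcal B}(-3)$. Since $\mathcal M\cdot\mathfrak f=6$, the surface $Y$ is projective. Serre duality on $\mathcal B$ gives
$$H^i(Y,\mathcal M)=H^{1-i}(\mathcal B,\mathcal N(3))^\vee .$$
By hypothesis $H^0(\mathcal M)\neq0$, and by (2) $\chi(\mathcal M)=-1$. As $K_Y\cdot\mathcal M=1$, Riemann–Roch gives $\mathcal M^2=-3$.

Every horizontal curve has fibre degree divisible by $6$. So a member of $|\mathcal M|$ has the form $C+N$, where $C$ is irreducible, $K_Y\cdot C=1$, and $N$ is effective and vertical. We have $\mathcal M\cdot N\ge0$ and $N^2\le0$. By adjunction,
$$-3\le C^2=-3-2\,\mathcal M\cdot N+N^2\le-3 .$$
Thus $N^2=\mathcal M\cdot N=0$, which forces $N=0$. So $C$ is a smooth rational $(-3)$-curve. It has degree zero on the $E_8$ curves and hence misses them. ∎

## 3. Solving the rank condition

**Proposition 3.** There is an admissible pair $(k,p)$ for which $\mathrm{ev}$ is not surjective.

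Put
$$\Pi_d=\{f_0(t)+\lambda f_1(t):\deg f_0\le d,\ \deg f_1\le d-2\}.$$
Call a Laurent expression $f$ *of degree $d$ at infinity* if $s^df\in\mathbb C[[s]]+\mathbb C[[s]]s^2\lambda$. Elements of $\Pi_d$ restrict to sections of $\mathcal O_\Sigma(d)$.

Let $\overline\Pi_6\subset H^0(\mathcal O_\Sigma(6))$ be the image of $\Pi_6$. Since $\dim\Pi_6=12$ and $2a\lambda+3b$ vanishes on $\Sigma$,
$$\dim\overline\Pi_6\le11. \tag{3}$$

Let $\Psi_2,\Psi_3$ be the maps $\Psi$ attached to $F$ and $G$. Apply Lemma 1 to $s^4F$ and $s^4G$. It shows that a form which is regular in the frame at infinity has $\Psi$ of degree $2$ at infinity. It also shows that $\Psi_2,\Psi_3$ induce isomorphisms $\mathcal L_2^4\cong\mathcal O_\Sigma(2)\cong\mathcal L_3^3$.

### 3.1. The quartic

Put $w=\lambda-p/3$. Differentiating $I$ and $J$ gives
$$\Psi_2(B^4)=-4(w+p)/\tau,\qquad\Psi_2(AB^3)=2,\qquad\Psi_2(A^2B^2)=-\tfrac23(pw+4r),$$
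$$\Psi_2(A^3B)=\tau w,\qquad\Psi_2(A^4)=\tau^2-4r\tau(w+p).$$
Let $c$ run through the nine cubic forms
$$AB^2,\quad A^2B,\quad A^3/\tau,\quad A^3,\quad \tau e^2B,\quad\tau^2e^2B,\quad\tau e^3,\quad\tau^2e^3,\quad\tau^3e^3 .$$
For each of them, $s^3c$ is regular at infinity, and $\Psi_2(ec)$ and $\Psi_2(Bc)$ are polynomials. So $\Psi_2(ec)\in\Pi_5$ and $\Psi_2(Bc)\in\Pi_6$. Up to nonzero constants, the nine values $\Psi_2(ec)$ are
$$pw+r,\quad \tau w-\tfrac23r(pw+4r),\quad h_1,\ \tau h_1,\quad h_2,\ \tau h_2,\quad h_3,\ \tau h_3,\ \tau^2h_3,$$
where
$$\begin{aligned}h_1&=\tau-3rw-4pr,\\ h_2&=\tau^2w-2pr\tau w-2r^2\tau-4r^3(w+p),\\ h_3&=\tau^3-4pr\tau^2-4pr^2\tau w-8r^3\tau-4r^4(w+p).\end{aligned}$$
If $p\neq0$, they span a hyperplane in the ten-dimensional space $\Pi_5$. Solving recursively, this hyperplane is the kernel of the following functional $\mu$.

| $i$ | $\mu(\tau^i)$ | $\mu(\tau^iw)$ |
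|---|---|---|
| 0 | $p$ | $-r$ |
| 1 | $4p^2r-3r^2$ | $2pr^2$ |
| 2 | $16p^3r^2-6pr^3$ | $16p^2r^3-10r^4$ |
| 3 | $64p^4r^3+20p^2r^4-28r^5$ | $80p^3r^4-36pr^5$ |
| 4 | $256p^5r^4+288p^3r^5-204pr^6$ | |
| 5 | $1024p^6r^5+2048p^4r^6-760p^2r^7-264r^8$ | |

On $\Sigma$ we have $B\,\Psi_2(ec)=e\,\Psi_2(Bc)$. Therefore
$$B\cdot\ker\mu\subset e\cdot\overline\Pi_6\quad\text{in }H^0(\Sigma,\mathcal L_2(6)). \tag{4}$$

### 3.2. The cubic

Put
$$\kappa=\lambda+\tfrac14,\quad\zeta=1+\tfrac32(k-\kappa),\quad\upsilon=\tfrac12(\kappa-3k),\quad\eta=\tfrac14\big((1+6k)\kappa-9k\big).$$
The values of $\Psi_3$ on monomials are:

| $Z^3$ | $UZ^2$ | $VZ^2$ | $U^2Z$ | $UVZ$ | $V^2Z$ | $U^3$ | $U^2V$ | $UV^2$ | $V^3$ |
|---|---|---|---|---|---|---|---|---|---|
| $\zeta$ | $t$ | $1-\kappa$ | $t\upsilon$ | $\eta$ | $1$ | $t^2+3kt\zeta$ | $t\kappa$ | $\upsilon$ | $2+3k\zeta s$ |

The first two entries come from differentiating $a\lambda+b$ in $k$ and in $v$. The others are then determined by $\Psi_3(\mathfrak{sl}_3\cdot G)=0$.

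Let $G_1=\frac13\partial G/\partial U=sU^2-VZ+Z^2$. For a linear form $P$ with $U$-coefficient $P_U$, the table gives
$$\Psi_3(G_1P)=P_U\,g,\qquad g=2t+3k\zeta-\eta=\tfrac23(2a\lambda+3b).$$

Define four quadrics $q_j$ and four scalars $\theta^{(j)}$:

| $j$ | $q_j$ | $\theta^{(j)}$ |
|---|---|---|
| 1 | $sU^2+\frac32k\,sUZ$ | $-\frac12k^2s+\frac13k^4s^2$ |
| 2 | $L_0V+\frac16k^2sUZ$ | $-\frac16k^3s+\frac29k^5s^2$ |
| 3 | $L_0^2$ | $\frac19k^6s^2$ |
| 4 | $tL_0^2-\frac23k^3L_0Z-\frac1{18}k^5sUZ$ | $-\frac1{18}k^6s+\frac1{27}k^8s^2$ |

Each $s(q_j-\theta^{(j)}G_1)$ is regular at infinity. To check this, work modulo the $\mathbb C[[s]]$-span of
$$tL^2,\quad LV,\quad sLZ,\quad sV^2,\quad s^2VZ,\quad s^3Z^2.$$
In the coordinates $(sVZ,\ sZ^2,\ s^2Z^2)$ one has
$$sU^2\equiv(2k^2,k^2,-\tfrac23k^4),\qquad sUZ\equiv(-k,-k,\tfrac13k^3),\qquad L_0V\equiv(\tfrac13k^3,0,0),$$
$$L_0^2\equiv(0,0,\tfrac19k^6),\qquad tL_0^2-\tfrac23k^3L_0Z\equiv(0,-\tfrac19k^6,0),$$
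$$sG_1\equiv(-1,1,k^2),\qquad s^2G_1\equiv(0,0,1).$$

For $\mathbf c\in\mathbb C^4$, put $q=\sum c_jq_j$ and $\theta=\sum c_j\theta^{(j)}=\theta_1s+\theta_2s^2$. For $P\in H^0(\mathcal V_3(d))$ with $d=2$ or $3$, define
$$\psi(P)=\Psi_3(qP)-(\theta P_U)_+\,g .$$
Here $(\cdot)_+$ is the polynomial part in $t$, and $(\cdot)_-$ will denote the remainder.

Since $P$ is a $\mathbb C[t]$-combination of $U,tV,Z$, the table shows that $\psi(P)$ is a polynomial. Also
$$\psi(P)=\Psi_3\big((q-\theta G_1)P\big)+(\theta P_U)_-\,g,$$
so $\psi(P)$ has degree $d+3$ at infinity. The terms involving $g$ vanish on $\Sigma$. Consequently
$$\psi(P)\in\Pi_{d+3},\qquad\psi(P)|_\Sigma=\hat q\cdot P|_\Sigma, \tag{5}$$
for a section $\hat q$ of $\mathcal L_3^{-1}(3)$ that does not depend on $P$.

A basis of $H^0(\mathcal V_3(2))$ is
$$P_1=Z,\quad P_2=U+kZ,\quad P_3=tV,\quad P_4=tP_2,\quad P_5=t^2L .$$
Write $\psi_i=\psi(P_i)$. Then
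$$\psi_4=t\psi_2-\theta_1g,\qquad\psi_5=t\big(\psi_4+k\psi_3-\tfrac13k^3\psi_1\big)-\theta_2g. \tag{6}$$
Define the $5\times4$ matrix $M(k,p)$ by $M\mathbf c=(\mu(\psi_i))_i$. Its entries lie in $\mathbb Z[\frac16][k,p]$.

**Lemma 4.** If $p\ne0$, $M\mathbf c=0$, and $\hat q$ vanishes nowhere on $\Sigma$, then $\mathrm{ev}$ is not surjective.

*Proof.* The source of $\mathrm{ev}$ is $e\,H^0(\mathcal V_3(3))+B\,H^0(\mathcal V_3(2))$. By (5) and (4), multiplication by $\hat q$ carries the image of $\mathrm{ev}$ injectively into
$$e\,\overline\Pi_6+B\ker\mu\subset e\,\overline\Pi_6 .$$
By (3), the image has dimension at most $11$. The target has dimension $12$. ∎

### 3.3. A solution modulo 7

Work over $\mathbb F_7$ at $(k,p)=(4,3)$. There
$$a=5,\quad b=t+3,\quad r=5,\quad\delta=6,\quad\kappa=w+3,\quad g=2t+2\kappa+2 .$$
To first order, $dr=2\,dk+3\,dp$ and $d\delta=5\,dp$. On the basis $(1,t,\dots,t^5\mid\kappa,t\kappa,t^2\kappa,t^3\kappa)$, the table of §3.1 gives
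$$\begin{aligned}\mu&=(3,3,6,4,2,1\mid4,0,2,6),\\ \partial_k\mu&=(0,5,0,6,1,3\mid5,0,1,0),\\ \partial_p\mu&=(1,5,6,0,0,2\mid1,2,0,2).\end{aligned}$$
The tables of §3.2 give:

| | $\psi_1$ | $\psi_2$ | $\psi_3$ | $\theta_1,\theta_2$ |
|---|---|---|---|---|
| $q_1$ | $4\kappa$ | $t+6+\kappa$ | $2+(t+6)\kappa$ | $6,6$ |
| $q_2$ | $4+4\kappa$ | $3+t\kappa$ | $6t+4+(4t+3)\kappa$ | $1,2$ |
| $q_3$ | $2t+4+(4t+1)\kappa$ | $t^2+4t+3+(3t+2)\kappa$ | $2t+(t^2+3t+6)\kappa$ | $0,4$ |
| $q_4$ | $2t^2+t+5+(4t^2+t+2)\kappa$ | $t^3+4t^2+4t+5+(3t^2+4t+1)\kappa$ | $2t^2+3t+1+(t^3+3t^2+t+3)\kappa$ | $5,5$ |

Together with (6), this yields
$$M=\begin{pmatrix}2&0&1&4\\4&2&0&2\\2&0&4&6\\2&5&1&4\\0&4&5&1\end{pmatrix}.$$
This matrix has rank $3$. Its kernel is spanned by $\mathbf c=(6,0,1,2)$. Its left kernel is spanned by $\ell_1=(1,1,3,1,0)$ and $\ell_2=(0,5,4,0,1)$.

For this fixed $\mathbf c$, the polynomials $\psi_i$ and their derivatives in $k$ are:

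| $i$ | $\psi_i$ | $\partial_k\psi_i$ |
|---|---|---|
| 1 | $4t^2+4t+(t^2+6t+1)\kappa$ | $t^2+6t+5+4\kappa$ |
| 2 | $2t^3+2t^2+4t+(6t^2+4t+3)\kappa$ | $5t^2+5t+4+(5t^2+1)\kappa$ |
| 3 | $4t^2+t+(2t^3+4t+6)\kappa$ | $2t^2+2t+3+2t\kappa$ |
| 4 | $2t^4+2t^3+4t^2+6t+6+(6t^3+4t^2+3t+6)\kappa$ | $5t^3+5t^2+t+(5t^3+t)\kappa$ |
| 5 | $2t^5+2t^4+4t^2+4t+5+(6t^3+3t^2+4t+5)\kappa$ | $5t^4+4t^3+3t+1+(5t^3+t^2+5t+1)\kappa$ |

The $\psi_i$ do not depend on $p$. Hence
$$(\partial_kM)\mathbf c=(4,5,6,0,4),\qquad(\partial_pM)\mathbf c=(1,1,5,0,1).$$
Pairing these vectors with $\ell_1,\ell_2$ gives $\begin{pmatrix}6&3\\4&5\end{pmatrix}$, whose determinant is $4\neq0$.

*Proof of Proposition 3.* Fix $c_3=1$. We have shown that the five equations $M\mathbf c=0$ in the five unknowns $k,p,c_1,c_2,c_4$ have a solution over $\mathbb F_7$ with invertible Jacobian. By Hensel's lemma it lifts to $\mathbb Z_7$. Embed $\mathbb Q_7$ in $\mathbb C$.

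Modulo $7$, the numbers $p,a,\delta$ are nonzero, and $\Delta=3-(t+3)^2$ has no root in $\mathbb F_7$. So the lifted pair is admissible and $p\ne0$.

It remains to check that $\hat q$ vanishes nowhere. Modulo $7$, the finite part of $\Sigma$ is given by $\kappa^2=4\kappa+6$ and $t=-\kappa-1$. It is $\operatorname{Spec}\mathbb F_{49}$, and on it $\psi_1=\kappa+3\neq0$. At infinity, $s^5\psi_5$ takes the value $2$ modulo $7$. So $\hat q$ is nonzero at all three points of $\Sigma$, and Lemma 4 applies. ∎

## 4. Proof of Theorem B

Let $\mathcal H$ and $\mathcal H_2$ be the spaces of $L^2$ sections of $L$ and $L^{\otimes2}$. We may assume $\mathcal H\neq0$. By cocompactness and the mean value inequality, the $L^2$ norm bounds the sup norm, and $L^2$ sections tend to $0$ at infinity. In particular, a product of two elements of $\mathcal H$ lies in $\mathcal H_2$.

### Step 1. A bound for Lelong numbers

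Let $D_0$ be the fixed divisor of $\mathcal H$, and give $L'=L(-D_0)$ an invariant metric. The two estimates above remain true for $\mathcal H$ viewed as sections of $L'$. This is because division by a local equation of $D_0$ is continuous. Scale the Kähler form $\omega$ so that it dominates the curvature forms of $L$ and $L'$.

Fix a point $x$ with trivial stabilizer that lies on no compact curve and is not a base point of $\mathcal H$.

**Claim.** For every $c>0$ there is a relatively compact open set $W\ni x$ such that every closed positive $(1,1)$-current $\Theta$ satisfies
$$c\,\nu(\Theta,x)\le\int_W\Theta\wedge\omega. \tag{7}$$
Here $\nu$ denotes the Lelong number.

Let $D$ be a noncompact irreducible closed curve. The base locus of $\mathcal H$ in $L'$ is discrete and invariant. Since $D$ is connected, it contains points $\gamma_jy_j$ with $\gamma_j\to\infty$ and $y_j\to y$, where $y$ is not a base point. Choose $\sigma\in\mathcal H$ with $\sigma(y)\neq0$. The sections $\gamma_j\sigma$ are uniformly bounded, but they do not tend to $0$ uniformly at infinity on $D$. So $\mathcal H|_D$ is infinite-dimensional.

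The sections vanishing to order at least $c$ at $x$ form a subspace of finite codimension. By the last paragraph, they have no common curve through $x$. Choose finitely many of them, $\sigma_i$, with an isolated common zero at $x$. Put $\varphi=\frac12\log\sum|\sigma_i|^2$, with norms taken in $L'$.

Add a constant so that $\varphi>0$ on the boundary of a small ball around $x$ containing no other common zero. Outside that ball, replace $\varphi$ by $\max(\varphi,0)$. Now $\varphi$ has compact support, $\omega+dd^c\varphi\ge0$, and the only pole of $\varphi$ is at $x$, with Lelong number at least $c$.

By [De, Chapter III], $(\omega+dd^c\varphi)\wedge\Theta$ is a positive measure with mass at least $c\,\nu(\Theta,x)$ at $x$. Take $W\supset\operatorname{supp}\varphi$. Stokes' theorem then gives (7).

### Step 2. Random subspaces

Let $\Omega=[0,1]^\Gamma$, with the product probability measure $|\cdot|$. The action of $\Gamma$ on $\Omega$ is essentially free and ergodic.

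A *field* is a measurable family $E=(E_z)_{z\in\Omega}$ of closed subspaces of $\mathcal H$, or of $\mathcal H_2$, with $E_{\gamma z}=\gamma E_z$. Let $\rho_z=\sum|\sigma_i|^2$, the sum running over an orthonormal basis of $E_z$. Put
$$\dim E=\int_\Omega\int_{X/\Gamma}\rho_z,$$
where the inner integral is over a fundamental domain.

This is the von Neumann dimension over $L^\infty(\Omega)\rtimes\Gamma$ (see [Ga]). It is faithful and continuous under decreasing intersections. It satisfies rank–nullity for bounded equivariant operators, and it equals $h_{(2)}$ on the constant field.

Let $j_E(z,N)$ be the rank of the map from $E_z$ to jets of order less than $N$ at $x$. For measurable $A\subset\Omega$, define a field
$$E(A,N)_z=\{\sigma\in E_z:\operatorname{ord}_{\gamma x}\sigma\ge N\text{ whenever }\gamma^{-1}z\in A\}.$$

**Lemma 5.**

(a) $\dim E-\dim E(A,N)\le\int_Aj_E(z,N)\,dz$.

(b) Suppose $j_E(\cdot,N)\ge m$ on a set $A_0$ of positive measure, and let $\epsilon>0$. Then some $A\subset A_0$ of positive measure satisfies
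$$\dim E-\dim E(A,N)\ge\frac{m|A|}{1+\epsilon}.$$

*Proof.* Part (a) is rank–nullity for the evaluation of jets, which is bounded by the Cauchy estimates.

For (b), choose measurable orthonormal vectors $e_1(z),\dots,e_m(z)\in E_z$ that are orthogonal to the sections of order at least $N$ at $x$. Shrink $A_0$ so that the functionals $\langle\cdot,e_i(z)\rangle$ on $E_z$ are uniformly bounded functionals of the jet. For $A\subset A_0$, the operator
$$\Phi_z:\sigma\mapsto\big(\langle\sigma,\gamma e_i(\gamma^{-1}z)\rangle\big)_{i,\ \gamma^{-1}z\in A}$$
is bounded on $E_z$ and kills $E(A,N)_z$. The operator $R=\Phi\Phi^*$ satisfies $\operatorname{tr}R=m|A|$ and
$$\operatorname{tr}R^2=m|A|+\int_A\ \sum_{\gamma\ne1,\ \gamma^{-1}z\in A}\ \sum_{i,j}|\langle e_i(z),\gamma e_j(\gamma^{-1}z)\rangle|^2\,dz .$$
For $A=A_0$ the series converges pointwise. So on a subset of $A_0$ of positive measure, its tail outside some finite set $\Gamma_0\subset\Gamma$ is at most $\epsilon m$. By freeness, this subset contains a set $A$ of positive measure with $\gamma A\cap A=\emptyset$ for all $\gamma\in\Gamma_0\setminus\{1\}$. Then
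$$\operatorname{rank}R\ge\frac{(\operatorname{tr}R)^2}{\operatorname{tr}R^2}\ge\frac{m|A|}{1+\epsilon}.\qquad∎$$

### Step 3. Jets grow faster than linearly

**Lemma 6.** Let $E\subset\mathcal H$ be a nonzero field and let $w>0$. Then for some $N$ we have $j_E(\cdot,N)>wN$ on a set of positive measure.

*Proof.* Suppose not. Fix $c>0$, and take $W$ as in (7). Choose $A_1$ of positive measure such that $\gamma A_1\cap A_1=\emptyset$ whenever $\gamma\ne1$ and $\gamma W\cap W\neq\emptyset$.

For large $N$, choose $A\subset A_1$ with $|A|=\dim E/(2wN)$. By Lemma 5(a), the field $E(A,N)$ is nonzero. By ergodicity it is nonzero almost everywhere. Let $\rho_z$ be its density function, and put
$$\Theta_z=\omega+dd^c\tfrac12\log\rho_z\ge0.$$
For $z\in A$ we have $\nu(\Theta_z,x)\ge N$.

Take a smooth compactly supported function $\phi\ge0$ whose translates sum to $1$. Then
$$\int_\Omega\int_X\phi\,\Theta_z\wedge\omega\le\int_X\phi\,\omega^2=:C_0 .$$
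Indeed, replace $\log\rho_z$ by $\max(\log\rho_z,-n)$. Its average over $\Omega$ is a bounded invariant function, so equality holds by Stokes' theorem. Now let $n\to\infty$ and use Fatou's lemma.

For almost every $z$, the sets $\gamma W$ with $\gamma^{-1}z\in A$ are disjoint. By (7) and equivariance,
$$cN|A|\le\int_A\int_W\Theta_z\wedge\omega\le C_0 .$$
Thus $c\dim E\le2wC_0$ for every $c$, a contradiction. ∎

### Step 4. Multiplication

For a field $E\subset\mathcal H$, let $E^2\subset\mathcal H_2$ be the closed span of products. We claim that
$$j_{E^2}(z,2N)\ge4j_E(z,N)-4N. \tag{8}$$
Let $i_1<\dots<i_l<N$ be the degrees in which the space of leading forms of $E_z$ at $x$ is nonzero. Let $d_1,\dots,d_l\le N$ be the dimensions of these spaces. Nonzero spaces of binary forms of dimensions $d$ and $d'$ have a product of dimension at least $d+d'-1$. Apply this in the distinct degrees $2i_1<i_1+i_2<2i_2<\dots<2i_l$. The total is at least $4\sum d_\nu-d_1-d_l-(2l-1)$, which proves (8).

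Fix $0<\alpha<4$, and let $E\subset\mathcal H$ be a nonzero field. Use Lemma 6 with $w$ large, and restrict to a set on which $j_E(\cdot,N)$ is constant. Apply Lemma 5(a) to $E$. Apply Lemma 5(b) and (8) to $E^2$ at order $2N$. Since $E(A,N)^2\subset E^2(A,2N)$, we obtain a proper subfield $E'=E(A,N)$ with
$$\dim E^2-\dim E'^2\ge\alpha(\dim E-\dim E'). \tag{9}$$

Now consider all fields $E\subset\mathcal H$ satisfying
$$\dim\mathcal H_2-\dim E^2\ge\alpha(\dim\mathcal H-\dim E).$$
This family contains $\mathcal H$ and is closed under decreasing countable intersections. Every chain has a countable cofinal subchain, because dimension is faithful. So the family has a minimal element, and by (9) that element is $0$. Hence $\dim\mathcal H_2\ge\alpha\dim\mathcal H$. Letting $\alpha\to4$ proves Theorem B. ∎

## 5. Proof of Theorem A

Take $Y$ and $C$ from Propositions 2 and 3. Then $Y$ is a Dolgachev surface of type $(2,3)$. It is simply connected, with $b_2=10$ and Kodaira dimension $1$ [BHPV].

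Contract $C$ and the $E_8$ configuration. These contractions give rational singularities, so the resulting surface $S$ is projective. It has $b_1=0$ and $b_2=1$. The pull-back of $K_S$ is $K_Y+\frac13C$, so $K_S$ is ample and $K_S^2=\frac13$.

It remains to show that $\Gamma=\pi_1(S^0)$ is trivial. **Suppose $\Gamma\ne1$.**

### 5.1. The three possible baskets

Let $Y^*$ be the complement in $Y$ of the $E_8$ configuration. Its fibration has only two multiple fibres, of coprime multiplicities. So the orbifold fundamental group of the base is trivial, and the fundamental group of a general fibre surjects onto $\pi_1(Y^*)$ [CKO, §4]. Thus $\pi_1(Y^*)$ is abelian.

The local group of the $E_8$ point is the binary icosahedral group $2I$, which is perfect. It therefore maps trivially to $\pi_1(Y^*)$, and so $\pi_1(Y^*)=\pi_1(Y)=1$. It follows that $\Gamma$ is normally generated by the local group $\mathbb Z/3$. Since $\Gamma\neq1$, this local group injects.

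Extend the universal cover of $S^0$ to a normal surface over $S$, and let $X$ be its minimal resolution. The kernel of $2I\to\Gamma$ is $1$, $\mathbb Z/2$ or $2I$. Accordingly, the normal cover is smooth, or has $A_1$ points, or has $E_8$ points.

In all cases $K_X$ is the pull-back of $K_S$. The group $\Gamma$ acts properly and cocompactly on $X$, and preserves a Kähler metric, since $X/\Gamma$ is a projective orbifold. We have $e(S^0)=1$. The Chern numbers of the orbifold $X/\Gamma$, and $\chi=(c_1^2+c_2)/12$, are therefore:

| singularities of the cover | $c_1^2$ | $c_2$ | $\chi$ |
|---|---|---|---|
| none | $1/3$ | $1+\frac13+\frac1{120}$ | $67/480$ |
| $A_1$ | $1/3$ | $1+\frac13+\frac2{60}$ | $17/120$ |
| $E_8$ | $1/3$ | $1+\frac13+9$ | $8/9$ |

In every case $c_1^2<3\chi$.

### 5.2. The group $\Gamma$ is not infinite

Suppose that it is. We use Atiyah's $L^2$ index theorem [At], in its form for proper cocompact actions [Wa]. It says that the $L^2$ Euler characteristic of $mK_X$ is $\chi+\binom m2c_1^2$.

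There are no nonzero $L^2$ holomorphic functions on $X$, so $h_{(2)}(K_X)\ge\chi$. The bundle $K_X$ has an invariant metric with semipositive curvature that is positive on a dense open set. By the Bochner–Kodaira identity and unique continuation, the higher reduced $L^2$ cohomology of $2K_X$ vanishes. Hence
$$h_{(2)}(K_X)\ge\chi>0,\qquad h_{(2)}(2K_X)=\chi+c_1^2. \tag{10}$$
As $\Gamma$ is infinite, the first inequality shows that $H^0(X,K_X)$ is infinite-dimensional.

We check the hypothesis of Theorem B. If $X$ had uncountably many irreducible compact curves, two distinct ones would be homologous. Then one of them, $D$, would satisfy $D^2\ge0$.

The image of $D$ in $S$ is ample, because $b_2(S)=1$. Its pull-back to $X$ is a locally finite sum of compact curves and has positive degree on $D$. So $D\cdot D'>0$ for some irreducible compact curve $D'$.

For large $n$, the divisor $D''=nD+D'$ has positive degree on each of its components. Hence $H^0(D'',(K_X-jD'')|_{D''})=0$ for all large $j$. Filtering by order of vanishing along $D''$ shows that $H^0(X,K_X)$ is finite-dimensional, a contradiction.

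So Theorem B applies. With (10) it gives $\chi+c_1^2\ge4\chi$, contrary to the table.

### 5.3. The group $\Gamma$ is not finite

Suppose that it is. Then $X$ is a minimal surface of general type. By the table, $(K_X^2,\chi(\mathcal O_X))$ is a positive integer multiple of $(160,67)$, $(40,17)$ or $(3,8)$. In each case
$$K_X^2<3\chi(\mathcal O_X)-10\le3p_g(X)-7 .$$
By the Castelnuovo–Beauville theorem [Be, Théorème 5.5], this inequality implies that the canonical map of $X$ has degree $2$ onto a birationally ruled surface. Its covering involution $\iota$ commutes with $\Gamma$.

If $\iota\in\Gamma$, then a ruled surface dominates $Y$, which is impossible. So $\iota$ induces a nontrivial involution of the minimal surface $Y$. This involution preserves the elliptic fibration and fixes the three points of the base under the fibres ${}_2I_0$, ${}_3I_0$ and $II^*$. It therefore acts on each fibre.

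If it has fixed points on a general fibre, they form a multisection of degree $4$. This is impossible, since all fibre degrees are divisible by $6$.

Otherwise it is translation by a nonzero $2$-torsion point of the Jacobian of the generic fibre. That Jacobian is $y^2=x^3+ax+b(t)$ up to a quadratic twist. But $x^3+ax+b(t)$ has no root in $\mathbb C(t)$, because $b$ has degree one. This is again a contradiction.

Hence $\pi_1(S^0)=1$, and Theorem A is proved. ∎
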